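\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{Theorem}{\bf Theorem}[section]
\newtheorem{Proposition}[Theorem]{\bf Proposition}
\newtheorem{Lemma}[Theorem]{\bf Lemma}
\newtheorem{Corollary}[Theorem]{\bf Corollary}
\newtheorem{Remark}[Theorem]{\bf Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\oB}{\overline{\mathbf{B}}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\tC}{\widetilde{\mathbf{C}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
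\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Height two ideals and a question of Murthy]{Height two ideals
in positive characteristic and a question of M. P. Murthy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A long-standing question of M.~P.~Murthy asks whether every locally
complete intersection ideal in a polynomial ring over a field is a
set-theoretic complete intersection. We prove that this is so for
ideals of height two, in any number of variables and over any field of
positive characteristic. More generally, in a smooth algebra over such
a field, a locally complete intersection prime ideal of height two is
the radical of a two-generated ideal if and only if its class in the
Chow group is torsion. The proof replaces linear isomorphisms of
vector bundles by additive ones. Using $\A^1$-homotopy theory, we
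change the normal bundle into one that has an additive automorphism
with no linear term. The eigenvectors and eigenvalues of this
automorphism lead to the two equations.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

It has been known since Macaulay that a prime ideal of height two may
need arbitrarily many generators (see \cite{sa}, and \cite{gp} for
recent explicit families). In connection with questions of J.~Sally
and Y.~Shimoda, S.~Goto, L.~O'Carroll and F.~Planas-Vilanova \cite{gop}
exhibited height two primes that are not complete intersections in
several classes of local and graded rings. They also observed that
every affine domain of dimension at least three has a prime needing
more generators than its height. In an affine domain, then, one can
only hope that two equations suffice up to radical.

The basic problem here is due to M.~P.~Murthy (see \cite{mu} and the
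survey \cite{ly1}). If an ideal $I$ of $k[x_1,\ldots,x_n]$ is locally
generated by a regular sequence of length $r$, is it a set-theoretic
complete intersection? That is, does it have the same radical as an
ideal generated by $r$ elements?

The answer is positive for curves, by work of D.~Ferrand, L.~Szpiro and
N.~Mohan Kumar \cite{fe,sz,mk}. In positive characteristic,
R.~C.~Cowsik and M.~V.~Nori \cite{cn} proved this for all affine
curves. M.~Boraty\'nski settled the case where $I/I^2$ is free
\cite{bo1}, and reduced the smooth case to a question about the zero
section of the normal bundle \cite{bo2}. There are also results for
surfaces, and general bounds on the number of equations that are close
to $n$ (see \cite{bms,ly2}). These results use either the small
dimension of the variety or a hypothesis on its normal bundle. As far
as we know, the question has remained open, in every characteristic,
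even for smooth threefolds in $\A^5$.

We answer it for $r=2$ in positive characteristic, with no restriction
on $n$ or on the field: \emph{every locally complete intersection
ideal of height two in a polynomial ring over a field of characteristic
$p>0$ is a set-theoretic complete intersection.} For a locally complete
intersection prime of height two in any smooth algebra over such a
field, the only obstruction is its class in the rational Chow group
(Theorem~\ref{main}). Our methods do not settle Murthy's question in
characteristic zero or in height greater than two.

In Section~\ref{reduction} we state the main theorem and, following
Boraty\'nski, pass to the zero section of a rank two bundle. The
position of the zero section does not depend on the linear structure of
the bundle. We may therefore use transition maps that are only
additive, that is, invertible matrices of Laurent polynomials in the
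Frobenius. We deduce the theorem from two propositions about such maps.

In Section~\ref{additive} we show that D.~Quillen's patching argument
\cite{qu2} applies to additive maps, so that they can be constructed by
obstruction theory. This proves the first proposition. The second is
proved in Section~\ref{periodic}. There we use F.~Morel's
$\A^1$-homotopy theory \cite{mo} and the representability theorems of
A.~Asok, M.~Hoyois and M.~Wendt \cite{ahw1,ahw2}, in the manner of
\cite{af}. We do not need to compute any new homotopy sheaf, since the
obstructions that arise are forced to be torsion by the action of
Frobenius. The idea of using Frobenius to compare bundles non-linearly
goes back to Quillen's work on the Adams conjecture \cite{qu1}.

\section{Murthy's question for ideals of height two}\label{reduction}

Throughout, $p$ is a fixed prime. An ideal $I$ of a Noetherian ring $A$
is a \emph{locally complete intersection of height two} if it is
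generated by a regular sequence of length two locally at each prime
containing it. If $A$ is smooth over a field, $[A/I]$ denotes the class
of the cycle of $\Spec(A/I)$ in the Chow group $\CH^2(A)$. Our main
result is the following.

\begin{Theorem}\label{main}
Let $A$ be a smooth algebra over a field of characteristic $p$, and let
$I\subset A$ be a locally complete intersection of height two.
\begin{itemize}
\item[$(a)$] If $[A/I]$ is torsion, then $\rad(I)=\rad(f,g)$ for some
$f,g\in A$.
\item[$(b)$] If $\rad(I)$ is prime, the converse holds.
\end{itemize}
\end{Theorem}

Since $\CH^2(k[x_1,\ldots,x_n])=0$, we obtain the answer to Murthy's
question.

\begin{Corollary}\label{murthy}
Let $k$ be a field of positive characteristic. Every locally complete
intersection ideal of height two in $k[x_1,\ldots,x_n]$ is a
set-theoretic complete intersection. In particular, every smooth closed
subvariety of codimension two in $\A^n_k$ is the set-theoretic
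intersection of two hypersurfaces.
\end{Corollary}

\begin{Remark}{\rm
The local hypothesis cannot be weakened to the Cohen--Macaulay
property. The ideal of maximal minors of a generic $2\times3$ matrix is
not a set-theoretic complete intersection in any characteristic
\cite{brs}.

On the other hand, the primes covered by Theorem~\ref{main} can need
arbitrarily many generators. Let $X$ be an affine variety that is an
affine-space bundle over $\PP^d$, and let $I$ be the ideal of the zero
section in the total space of $\cO(1)\oplus\cO$ over $X$. Its Chow class
is zero. The $d$-th Segre class of $I/I^2$ is not zero, so $I$ needs at
least $d+2$ generators.}
\end{Remark}

By a \emph{bundle} we mean a vector bundle, which we identify with its
total space. For a bundle $E$ of rank two on $X$, put
\[
\kappa(E)=1-[E]+[\det E]\in K_0(X).
\]
Theorem~\ref{main} will follow from the next statement.

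\begin{Theorem}\label{zero-section}
Let $X$ be an affine $\Fp$-scheme and $E$ a rank two bundle on $X$ such
that $\kappa(E)$ is torsion. Then there are two regular functions on $E$
whose set of common zeros is the zero section.
\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{main} using
Theorem~\ref{zero-section}]
For $(b)$, the cycle of $(f,g)$ represents $c_2(\cO^2)=0$. Both it and
the cycle of $I$ are positive multiples of the cycle of $\rad(I)$.

For $(a)$, note first that the Chern character of $\kappa(E)$ is a
multiple of $c_2(E)$. Hence, on a smooth variety, $\kappa(E)$ is torsion
whenever $c_2(E)$ is \cite[Example~15.2.16]{fu}.

The projective $A/I$-module $I/I^2$ lifts to the henselization of $A$
along $I$. So there is an \'etale $A$-algebra $A'$ with $A/I=A'/IA'$,
and a rank two bundle $E$ on $\Spec(A')$ with a section $\sigma$ whose
zero scheme is defined by $IA'$. Then $c_2(E)=[A'/IA']$ is torsion. Let
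$f_1,f_2$ be the functions given by Theorem~\ref{zero-section}. After
raising $f_1$ to a suitable power on each connected component, the cycle
of $(f_1,f_2)$ is $m$ times the zero section, for a single integer
$m\geq1$. The ideal $J'=(\sigma^*f_1,\sigma^*f_2)$ has the same radical
as $IA'$. Its cycle is $m$ times that of $IA'$, because $V(f_1,f_2)$ and
the zero section are Cohen--Macaulay and meet the image of $\sigma$
properly.

Since $A/I^n=A'/I^nA'$ for all $n$, there is an ideal $J$ of $A$ with
$\rad(J)=\rad(I)$, $A/J=A'/J'$ and $J/J^2=J'/J'^2$. We now apply Serre's
construction. Write $J=(a,b)+J^2$ and choose $s\in J$ with
$(1-s)J\subseteq(a,b)$. Over $A_{s(1-s)}$ the row $(a,b)$ is unimodular,
so it is the first row of a matrix in $SL_2$. Gluing by this matrix gives
a rank two bundle $F$ on $\Spec(A)$, with a section $\sigma'$ whose zero
scheme is defined by $J$. The class $c_2(F)=[A/J]=m[A/I]$ is torsion.
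Apply Theorem~\ref{zero-section} to $F$ and pull the two functions back
by $\sigma'$.
\end{proof}

\begin{Remark}\label{universal}{\rm
For $m\geq1$ and $N\geq2$, let $Y_{m,N}$ be the $\Fp$-scheme that
parametrizes an idempotent $N\times N$ matrix of rank two, with image
$E$, together with an isomorphism
\[
E^{\oplus m}\oplus\cO^N\cong(\det E)^{\oplus m}\oplus\cO^{m+N}.
\]
It is smooth and affine. A rank two bundle with $m\kappa(E)=0$ on an
affine $\Fp$-scheme $X$ is pulled back from $Y_{m,N}$ for some $N$. If
$X$ is Noetherian of dimension $d$, one can take $N=d+2$, by the
Forster--Swan bound and Bass's cancellation theorem. In particular, in
Theorem~\ref{zero-section} we may assume that $X$ is smooth over $\Fp$.}
\end{Remark}

We now introduce the maps that we shall use. Let $E,E'$ be bundles on an
$\Fp$-scheme $X$, and pass to the perfections of $X$, $E$ and $E'$. For
$i\in\Z$, let $E^{(p^i)}$ be the pull-back of $E$ by the $i$-th power of
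the Frobenius of $X$. Let $\tau^i:E\to E^{(p^i)}$ be the $X$-morphism
that raises the fibre coordinates to the power $p^i$. An \emph{additive
map} $E\to E'$ is a finite sum
\[
\eta=\sum_{i\in\Z}\eta_i\tau^i,\qquad \eta_i\in\Hom(E^{(p^i)},E').
\]
It is an \emph{additive isomorphism} if it has an inverse of the same
form. For example, the additive automorphisms of $\cO^2$ over $\Spec(R)$
form the group $GL_2(R_{\rm perf}[\tau^{\pm1}])$, where $\tau a=a^p\tau$.
The \emph{order} of $\eta$ is the least $i$ with $\eta_i\neq0$. Base
change does not lower the order, and the order of a composite is at
least the sum of the orders.

\begin{Proposition}\label{split}
Let $L$ be a line bundle on a smooth affine $\Fp$-scheme. Then
$L^M\oplus\cO$ is additively isomorphic to $\cO^2$ for some $M\geq1$.
\end{Proposition}

\begin{Proposition}\label{contract}
Let $E$ be a rank two bundle on a smooth affine $\Fp$-scheme, with
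$\kappa(E)$ torsion. Then $E$ is additively isomorphic to a bundle that
has an additive automorphism of positive order.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{zero-section} using
Propositions~\ref{split} and \ref{contract}]
By Remark~\ref{universal}, we may assume that $X$ is smooth. It is enough
to find the two functions on the perfection of $E$, since suitable
$p$-th powers of them are then regular on $E$. So we work with perfect
schemes. By Proposition~\ref{contract}, we may assume that $E$ has an
additive automorphism $\theta=\sum_{i\geq1}\theta_i\tau^i$. Put
$L=\det E$, and consider the morphism
\[
\delta:E\to L,\qquad \delta(x)=x\wedge\theta(x).
\]
Let $D=\delta^{-1}(0)$. At a point $x\neq0$ of $D$ we have
$\theta(x)=\lambda(x)x$ for a unique scalar $\lambda(x)$. It is not zero,
because $\theta$ is injective. Set $\lambda=0$ on the zero section.

We claim that $\lambda$ is a regular function on $D$. Over an open subset
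of $X$ where $E$ is trivial, write $\theta(x)=C(x)x$, where
\[
C(x)=\sum_{i\geq1}\theta_i\cdot\diag(x_1^{p^i-1},x_2^{p^i-1}).
\]
Since $C(0)=0$, the graph of $\lambda$ is the closed subset of
$E\times\A^1$ given by
\[
\theta(x)=\lambda x,\qquad \det(\lambda-C(x))=0.
\]
The second equation is monic in $\lambda$. So the projection from the
graph to $D$ is integral, and it is bijective on points with values in
any perfect field. It is thus a universal homeomorphism of perfect
schemes, hence an isomorphism \cite[Lemma~3.8]{bhs}. This proves the
claim.

As $E$ is affine, $\lambda$ extends to a function on $E$. For each
$M\geq1$, the morphism $(\delta^M,\lambda):E\to L^M\oplus\cO$ vanishes
exactly on the zero section. Compose it with the additive isomorphism of
Proposition~\ref{split}.
\end{proof}

\begin{Remark}{\rm
For $E=\cO^2$ and $\theta=\tau$, the pair $(\delta,\lambda)$ is
essentially Dickson's pair of invariants of $SL_2(\Fp)$. The descent of
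$\lambda$ along a universal homeomorphism is the device used in
\cite{cn}.}
\end{Remark}

\section{Additive isomorphisms up to homotopy}\label{additive}

From now on, schemes are smooth, separated and of finite type over
$\Fp$, unless they are given as closed subsets. A \emph{sheaf} is a
Zariski sheaf of spaces on such schemes, or on those with a morphism to
a given scheme $S$. We write $[V,\cY]=\pi_0\cY(V)$. The words
\emph{connected} and \emph{simply connected} refer to stalks. Zariski
cohomology on $V$ vanishes above $\dim V$, so $[V,\cY]$ is unchanged when
$\cY$ is replaced by its Postnikov truncation $\cY_{\leq t}$ with
$t\geq\dim V$.

Let $\Delta^\bullet$ be the cosimplicial affine space. For rank two
bundles $E,E'$ on $V$, let $\cI(E,E')(V)$ be the simplicial set of
additive isomorphisms $E\to E'$ over $V\times\Delta^\bullet$. These are
the morphisms of a simplicial groupoid whose objects are the rank two
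bundles on $V$. Let $\bC$ be the sheafification of its classifying space.
Define $\bB$ in the same way using linear isomorphisms, so that there is
a map $\bB\to\bC$. Sheafification is left exact, so the sheaf
$\bI(E,E')$ of paths in $\bC$ from $E$ to $E'$ is the sheafification of
$\cI(E,E')$. We put $\bG=\bI(\cO^2,\cO^2)$.

\begin{Lemma}\label{patching}
For affine $V$, the map $\cI(E,E')(V)\to\bI(E,E')(V)$ is a weak
equivalence. Consequently $\bI(E,E')$ is $\A^1$-invariant, and two
bundles on an affine $V$ with the same class in $[V,\bC]$ are additively
isomorphic.
\end{Lemma}

\begin{proof}
By \cite[\S3.3]{ahw1}, it suffices to show that $\cI=\cI(E,E')$ takes a
covering $V=V_f\cup V_g$ by two principal open sets to a homotopy
cartesian square. The square is strictly cartesian. We may assume that
$V=\Spec(R)$ with $R$ a domain and $fg\neq0$. We may also assume that
$\cI(V_f)$ and $\cI(V_g)$ are not empty. Put $\Gamma=\cI(E,E)$.

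Suppose that an additive automorphism over a polynomial ring
$R_{fg}[z,\ldots]$ is the identity at $z=0$. It and its inverse differ
from the identity by finitely many terms, each divisible by a positive
power of $z$. After the substitution $z\mapsto g^Nz$, with $N$ large,
both are defined over $R_f[z,\ldots]$. The same holds with $f$ and $g$
exchanged.

Let $\gamma(t)$ be an $n$-simplex of $\Gamma(V_{fg})$, where
$t=(t_1,\ldots,t_n)$ are coordinates centred at one of the vertices.
Apply the observation to $\gamma((y+z)t)\gamma(yt)^{-1}$ and to
$\gamma(0)^{-1}\gamma(zt)$. Choose $u\in f^NR$ and $v\in g^NR$ with
$u+v=1$. Then
\[
\gamma(t)=\bigl[\gamma((u+v)t)\gamma(ut)^{-1}\bigr]\cdot\gamma(0)\cdot
\bigl[\gamma(0)^{-1}\gamma(ut)\bigr],
\]
where the first factor lies in $\Gamma(V_f)$ and the last lies in
$\Gamma(V_g)$.

Hence the orbits of the simplicial group $\Gamma(V_f)\times\Gamma(V_g)$,
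acting on $\Gamma(V_{fg})$ from both sides, are unions of connected
components. Every orbit map is therefore a Kan fibration. After choosing
vertices of $\cI(V_f)$ and $\cI(V_g)$, the pull-back of the square is a
fibre of such an orbit map. The homotopy pull-back is the corresponding
homotopy fibre. So the two agree.
\end{proof}

\begin{Remark}\label{facts}{\rm
We recall what we need from $\A^1$-homotopy theory. Put
$S_w=\A^w\setminus\{0\}$, pointed at $(1,\ldots,1)$. The standard open
covering gives $S_w\simeq S^{w-1}\wedge\Gm^{\wedge w}$, and
$SL_2\simeq S_2$. The results quoted from \cite{mo} hold over finite
fields thanks to \cite{hk}.

$(a)$ The sheaf $\bB$ is $\A^1$-invariant and satisfies Nisnevich
descent, so it is the motivic classifying space $BGL_2$. For affine $V$,
the set $[V,\bB]$ is the set of isomorphism classes of rank two bundles
\cite[\S5]{ahw1}. The sheafification of
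$V\mapsto S_w(V\times\Delta^\bullet)$ is also $\A^1$-invariant and
satisfies Nisnevich descent \cite[\S4.2]{ahw2}.

$(b)$ The fibre $BSL_2$ of $\det:\bB\to B\Gm$ is simply connected. Its
homotopy sheaves $\pi_i$, $i\geq2$, are strictly $\A^1$-invariant. For
such sheaves Zariski and Nisnevich cohomology agree, and so the two
topologies give the same Postnikov tower. The contractions of $\pi_i$
satisfy
\[
(\pi_i)_{-w}(\Fp)=[S^{i-1}\wedge\Gm^{\wedge w},SL_2]_\bullet,
\]
the group of pointed $\A^1$-homotopy classes. If $Z\subset V$ is smooth
and closed of codimension $c$, with trivial normal bundle, then
$H^j_Z(V,\pi_i)\cong H^{j-c}(Z,(\pi_i)_{-c})$. See
\cite[Chapters~5 and 6]{mo}.

$(c)$ Let $i,w\geq1$ with $i+w\geq3$. The $n$-th power map on one factor
$\Gm$ of $S^i\wedge\Gm^{\wedge w}$ has class
$\sum_{j=0}^{n-1}\langle(-1)^j\rangle$ in the Grothendieck--Witt ring
\cite[Lemma~3.14, Corollary~6.43 and \S7.3]{mo}. Over $\Fp$ we have
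$2\langle-1\rangle=2$. So this map is $n$ times the identity whenever
$n\equiv0,1\pmod 4$, in particular for $n=p^2$.

$(d)$ The connectivity of $\Gr_r(\A^n)\to BGL_r$ tends to infinity with
$n$, and that of $BGL_r\to BGL$ tends to infinity with $r$. The space
$\Z\times BGL$ represents $K$-theory. See \cite[\S4.3]{mv} and
\cite[Chapters~6 and 8]{mo}.}
\end{Remark}

\begin{Remark}\label{degree}{\rm
Let $\cH$ be an $\A^1$-invariant sheaf of groups over $S$, and let
$w\geq2$. Let $\Pi_w(\cH)$ be the kernel of the restriction
$[S\times S_w,\cH]\to[S,\cH]$ to the base point. It is abelian, since
$S_w$ is a suspension. By $(a)$, the homotopy classes of self-maps of
$S_w$ are the same for the Zariski and the Nisnevich topology. So $(c)$
applies, although $\cH$ need not satisfy Nisnevich descent. Thus, for
$n\equiv0,1\pmod4$, raising $b$ of the coordinates of $S_w$ to the $n$-th
power induces multiplication by $n^b$ on $\Pi_w(\cH)$.}
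\end{Remark}

On $\PP^N$ we write $U_a=\{z_a\neq0\}$ and $*=(1:\cdots:1)$. We denote by
$\mu_n$ the map that raises all coordinates to the $n$-th power. It
fixes $*$, preserves each $U_a$, and satisfies $\mu_n^*\cO(1)=\cO(n)$. We
always trivialize $\cO(1)$ on $U_a$ by $z_a$. The absolute Frobenius is
denoted by $\phi$.

\begin{Proposition}\label{two-lines}
For each $N$ there is an $M\geq1$ such that $E=\cO(1,0)\oplus\cO$ and
$E_M=\cO(1,M)\oplus\cO$ have the same class in $[\PP^N\times\PP^N,\bC]$.
The same then holds for every multiple of $M$.
\end{Proposition}

\begin{proof}
Pull-back by $1\times\mu_n$ preserves $E$ and replaces $M$ by $Mn$. This
gives the last assertion.

Let $h=\diag(\tau,\tau^{-1})$. For every line bundle $K$ it defines an
additive isomorphism $K\oplus\cO\to K^p\oplus\cO$. By Whitehead's lemma,
$h$ is a product of elementary matrices over $\Fp[\tau^{\pm1}]$. Hence
its class in $[\Spec(\Fp),\bG]$ is trivial.

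Order the charts $U_a\times U_b$ lexicographically by $(b,a)$. We
construct a section $\alpha$ of $\bI(E,E_M)$, trivial at $(*,*)$, one
chart at a time. At each step we allow ourselves to modify $\alpha$ and
to multiply $M$ by a positive integer. We start with $M=p-1$ and the
obvious isomorphism on $\PP^N\times U_0$.

Let $b\geq1$, and suppose that $\alpha$ is defined on the union $V$ of
the charts preceding $U_a\times U_b$. The set $V\cap(U_a\times U_b)$ is
the complement, in $U_a\times U_b$, of
\[
z_0=\cdots=z_{a-1}=z'_0=\cdots=z'_{b-1}=0.
\]
So it is the product of $S_w$ with an affine space, where $w=a+b$. Using
the trivializations on $U_a\times U_b$, the restriction of $\alpha$ gives
a class $o(\alpha)\in[S_w,\bG]$. If this class is trivial, then $\alpha$
extends over the new chart.

If $w=1$, then $(a,b)=(0,1)$ and we are at the first step. Up to
inversion,
\[
o(\alpha)=\diag(z^{p-1},1)=h\,\diag(z,1)\,h^{-1}\diag(z,1)^{-1},
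\]
which is trivial because $h$ is.

Let $w\geq2$, so that $o(\alpha)\in\Pi_w(\bG)$. Let $D\subseteq\Pi_w(\bG)$
be the subgroup formed by the restrictions of the classes in
$[V,\bI(E,E)]$ that are trivial at $(*,*)$. Two choices of $\alpha$
differ by such a class. So the possible values of $o(\alpha)$ form one
coset of $D$.

Now $\alpha'=h^{-2}\circ(\phi^2)^*\alpha\circ h^2$ is another choice.
Conjugation by $h$ acts trivially on $\Pi_w(\bG)$, so Remark~\ref{degree}
gives $o(\alpha')=p^{2w}o(\alpha)$. Hence
\[
(p^{2w}-1)\,o(\alpha)\in D.
\]
Pull back by $1\times\mu_n$, where $n=4(p^{2w}-1)$. This leaves $V$, $E$
and $D$ unchanged, and replaces $o(\alpha)$ by $n^bo(\alpha)\in D$. We
can now modify $\alpha$ so that it extends.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
Write $L$ as the pull-back of $\cO(1)$ by a morphism to
$\{*\}\times\PP^N$, and apply Proposition~\ref{two-lines} and
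Lemma~\ref{patching}.
\end{proof}

We shall also need a variant of this argument in which the obstructions
are torsion for a different reason.

\begin{Remark}\label{rational}{\rm
A simply connected sheaf $\cY$ has a functorial rationalization
$\cY\to\cY_\Q$, with homotopy sheaves $\pi_i(\cY)\otimes\Q$. To construct
it, localize sectionwise at the self-maps of positive degree of $S^2$,
and sheafify. This commutes with passage to stalks.

For a connected sheaf of groups $\cH$, put $\cH_\Q=\Omega((B\cH)_\Q)$.
Then $[V,\cH]$ is a nilpotent group, and $[V,\cH_\Q]$ is its
rationalization. As in \cite[Chapter~II]{hmr}, this follows by induction
on the Postnikov tower of $B\cH$. The tower consists of principal
fibrations, only finitely many stages matter on $V$, and cohomology on
$V$ commutes with tensoring by $\Q$.}
\end{Remark}

\begin{Lemma}\label{killing}
Let $\cH$ be a connected $\A^1$-invariant sheaf of groups over $S$, and
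let $N\geq2$. Suppose that $\xi\in[S\times\PP^N,B\cH]$ is trivial on each
$S\times U_w$ and becomes trivial in $(B\cH)_\Q$. Then
$(1\times\mu_n)^*\xi$ is trivial for some $n\geq1$.
\end{Lemma}

\begin{proof}
The hypotheses are preserved by these pull-backs. Put
$V_w=U_0\cup\cdots\cup U_w$, and suppose that $\xi$ is trivial on
$S\times V_{w-1}$. Choose trivializations there and on $S\times U_w$ that
agree on $S\times\{*\}$. They differ by a class $o\in[S\times S_w,\cH]$.
Since $[S\times U_w,\cH]=[S,\cH]$, the restriction of $\xi$ to
$S\times V_w$ is trivial if and only if $o$ lies in the image $D$ of
$[S\times V_{w-1},\cH]$.

The same criterion holds for $\cH_\Q$. By Remark~\ref{rational}, it
follows that $o^m\in D$ for some $m\geq1$. Put $n=4m$. It suffices to
show that $\mu_n^*o=o^{n^w}$. Then the pull-back of $\xi$ is trivial on
$S\times V_w$, and we can continue by induction on $w$.

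For $w\geq2$ this is Remark~\ref{degree}. For $w=1$, choose also a
trivialization on $S\times U_2$ that agrees with the other two on
$S\times\{*\}$. The transition classes $g_{ij}\in[S\times\Gm,\cH]$ are
trivial at $1$. In $[S\times\Gm^2,\cH]$ they satisfy
$g_{01}(z)g_{12}(z')=g_{02}(zz')$. Setting $z=1$ or $z'=1$ shows that all
three are equal to $o$. So $o(zz')=o(z)o(z')$, and $\mu_n^*o=o^n$.
\end{proof}

\section{Additive automorphisms of positive order}\label{periodic}

In this section we prove Proposition~\ref{contract}. If $E^{(q)}\cong E$
for some power $q>1$ of $p$, there is nothing to do. This fails whenever
$\det E$ is not torsion. We shall correct the determinant of $E^{(q)}$
by an additive isomorphism whose order is bounded below independently of
$q$. We then show that the corrected Frobenius has a finite orbit.

For a line bundle $K$ on $V$, let $\bB_K$ be the fibre of
$\det:\bB\to B\Gm$ over $K$. It is a simply connected sheaf over $V$,
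pointed by $K\oplus\cO$. A trivialization of $K$ identifies it with
$BSL_2$. Its homotopy sheaves are therefore twisted forms $\pi_i(K)$ of
the sheaves $\pi_i$. A section of $\bB_K$ is \emph{rationally split} if
its class in $[V,(\bB_K)_\Q]$ is the base point.

When an integer $t\geq2$ has been fixed, we write $\oB=\bB_{\leq t}$ and
$\oB_K=(\bB_K)_{\leq t}$. By Remark~\ref{facts}$(d)$, in constructing
maps from a space $BGL_r$ to these truncations, we may replace $BGL_r$ by
a large finite-dimensional Grassmannian.

\begin{Lemma}\label{torsion}
\begin{itemize}
\item[$(a)$] The endomorphism $\phi^2$ of $SL_2$ induces multiplication
by $p^4$ on each $\pi_i$.
\item[$(b)$] Let $Z\subset V$ be a closed subset with a finite
stratification by schemes of the form $\A^a\times\Gm^b$. Suppose that
each stratum has codimension at least three in $V$ and lies in an open
set on which $K$ is trivial. Then all the groups $H^j_Z(V,\pi_i(K))$ are
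torsion.
\end{itemize}
\end{Lemma}

\begin{proof}
$(a)$ By Remark~\ref{facts}$(c)$, the map $\phi^2$ is $p^4$ times the
identity of $SL_2\simeq S^1\wedge\Gm^{\wedge2}$. Since $SL_2$ is a group,
this is the class of $g\mapsto g^{p^4}$.

$(b)$ We use the long exact sequences of the stratification, excision and
Remark~\ref{facts}$(b)$. All bundles on the strata are trivial, so we
are reduced to the cohomology of $(\pi_i)_{-c}$ on $\A^a\times\Gm^b$,
where $c\geq3$. This cohomology is concentrated in degree zero, and it
is a finite sum of groups $(\pi_i)_{-w}(\Fp)$ with $w\geq c$.

Frobenius is a natural endomorphism of every presheaf on $\Fp$-schemes.
So it commutes with every class
$\beta:S^{i-1}\wedge\Gm^{\wedge w}\to SL_2$. Thus
\[
p^{2w}\beta=\beta\circ\phi^2=\phi^2\circ\beta=p^4\beta,
\]
and $\beta$ is torsion because $w\geq3$.
\end{proof}

\begin{Lemma}\label{rat-split}
If $E$ is a rank two bundle on $V$ and $\kappa(E)$ is torsion, then $E$
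is rationally split.
\end{Lemma}

\begin{proof}
Fix $t\geq\dim V$, and take $k$ large compared with $t$. Let
$\oB_\Q\to B\Gm$ be the fibrewise rationalization of $\oB\to B\Gm$. We
claim that $\bB\to\oB_\Q$ extends, over $B\Gm$, along the stabilization
map $\bB\to BGL_{k+2}$.

Let $\cU$ be the tautological bundle on a Grassmannian that models
$BGL_{k+2}$. The stabilization map is modelled by the inclusion of the
open set of injective maps in the bundle $\Hom(\cO^k,\cU)$. Its
complement $Z$ has codimension three. Stratify $Z$ first by the Schubert
cells of the base. Then stratify the matrices of rank less than $k$ by
the orbits of the two triangular groups. The strata are as in
Lemma~\ref{torsion}$(b)$. The obstructions to the extension lie in the
groups $H_Z^{i+1}(\Hom(\cO^k,\cU),\pi_i(\det\cU))\otimes\Q$, which
therefore vanish. This proves the claim.

Put $L=\det E$, and let $\bB'_L$ be the fibre of $BGL_{k+2}\to B\Gm$ over
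$L$. The extension gives a map $\bB'_L\to(\oB_L)_\Q$, which factors
through $(\bB'_L)_\Q$. So it suffices to show that $E\oplus\cO^k$ and
$L\oplus\cO^{k+1}$ have the same class in $[V,(\bB'_L)_\Q]$.

Subtracting the class of $L\oplus\cO^{k+1}$ in $K$-theory gives a map
$\bB'_L\to BSL$. Locally it is the map $BSL_{k+2}\to BSL$, so it is
highly connected. Hence
\[
[V,(\bB'_L)_\Q]=[V,BSL]\otimes\Q\subseteq K_0(V)\otimes\Q.
\]
The class of $E\oplus\cO^k$ in this group is $-\kappa(E)=0$.
\end{proof}

The next lemma provides a way of changing the determinant.

\begin{Lemma}\label{transport}
Fix $t$. There is an $M\geq1$ and there are pointed maps
\[
\rho_L:\oB_K\longrightarrow\oB_{K\otimes L^M},
\]
natural in the scheme and in the pair of line bundles $K,L$, such that
$\rho_{\cO}$ is the identity. Replacing $\rho_L$ by $\rho_{L^n}$ replaces
$M$ by $Mn$.
\end{Lemma}

\begin{proof}
We construct a map $\rho:\bB\times B\Gm\to\oB$ that lifts
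$(E,L)\mapsto\det E\otimes L^M$. We require it to be the canonical map on
$\bB\times\{*\}$, and to send $(K\oplus\cO,L)$ to
$(K\otimes L^M)\oplus\cO$. Such a map factors through $\oB\times B\Gm$
and gives the lemma.

Model $\bB$ by the total space of the tautological rank two bundle $\cU$
on a Grassmannian $\Gr$. The map $K\mapsto K\oplus\cO$ is then modelled
by the inclusion of the complement of the zero section. Model
$\{*\}\subset B\Gm$ by $U_0\subset\PP^N$. Regarding $\Gr$ as the zero
section, put
\[
Z_b=\Gr\times\{z_0=\cdots=z_{b-1}=0\}\subset\cU\times\PP^N.
\]
Then $\rho$ is prescribed on the complement of $Z_1$, and $Z_1$ has
codimension three.

Start with $M=1$, and lift through the finite Postnikov tower of
$\oB\to B\Gm$. At each stage there is an obstruction
\[
o\in H^{i+1}_{Z_1}\bigl(\cU\times\PP^N,\pi_i(\det\cU\otimes\cO(M))\bigr).
\]
Pull-back by $1\times\mu_n$ turns a partial lift for $M$ into one for
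$Mn$. It is therefore enough to kill $o$ by such a pull-back.

Suppose that $o$ comes from a class $o_b$ with support in $Z_b$, where
$b\geq1$. By Lemma~\ref{torsion}$(b)$, $o_b$ is torsion. By excision, its
restriction to the complement of $Z_{b+1}$ can be computed on
$\cU\times U_b$. There $\cO(M)$ is trivialized, and the coefficients come
from $\Gr$. The pair formed by $U_b$ and the complement of
$\{z_0=\cdots=z_{b-1}=0\}$ has quotient $S^b\wedge\Gm^{\wedge b}$.
Cohomology is stable under suspension, so Remark~\ref{facts}$(c)$ shows
that $\mu_n$ multiplies this restriction by $n^b$ when $4\mid n$.

For suitable $n$, the pull-back of $o$ therefore comes from a class with
support in $Z_{b+1}$. Since $Z_{N+1}$ is empty, finitely many steps kill
$o$.
\end{proof}

Let $X$ be affine, with $\dim X\leq t$. Then $[X,\oB]$ is the set of
isomorphism classes of rank two bundles. So each rank two bundle $F$ and
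line bundle $L$ on $X$ determine a rank two bundle $\rho_L(F)$, up to
isomorphism.

\begin{Proposition}\label{uniform}
Let $X$ be affine, and let $m\geq1$. One can choose $t$, $M$ and $\rho$
as in Lemma~\ref{transport}, and an integer $c$, with the following
property. For every rank two bundle $F$ on $X$ with $m\kappa(F)=0$, and
every line bundle $L$ on $X$,
\begin{itemize}
\item[$(a)$] $m\kappa(\rho_L(F))=0$;
\item[$(b)$] there is an additive isomorphism $F\to\rho_L(F)$ of order at
least $-c$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $d=\dim X$, and let $Y=Y_{m,d+2}$ be as in Remark~\ref{universal}.
Let $E$ be the universal bundle on $Y$, and put $K=\det E$. Set
$N=\dim Y+d+2$ and $t=\dim Y+N$. Every line bundle on $X$ or $Y$ is
pulled back from $\cO(1)$ on $\PP^N$. Choose $M$ so that both
Proposition~\ref{two-lines} and Lemma~\ref{transport} hold.

\medskip

\noindent{\em Step 1. Proof of $(a)$.} Let $F^\times$ be the complement
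of the zero section in $F$. By the localization sequence,
$K_0(F^\times)=K_0(X)/(\kappa(F^*))$. Moreover,
$\kappa(F^*)=[\det F]^{-1}\kappa(F)$.

Over $F^\times$ the bundle $F$ has a nowhere vanishing section, so it has
the same class in $[F^\times,\bB]$ as $\det F\oplus\cO$. The map $\rho_L$
is pointed and $\dim F^\times\leq t$. So the corresponding statement holds
for $\rho_L(F)$. Thus $\kappa(\rho_L(F))$ vanishes in $K_0(F^\times)$,
and it is a multiple of $\kappa(F)$. This proves $(a)$ for $\rho$, and
equally for each of its modifications $L\mapsto\rho_{L^n}$.

\medskip

\noindent{\em Step 2. The universal case of $(b)$.} Put
$K'=K\otimes\cO(M)$ on $Y\times\PP^N$. Since $\dim(Y\times\PP^N)=t$, the
class $\rho_{\cO(1)}(E)$ lifts uniquely to a class
$E'\in[Y\times\PP^N,\bB_{K'}]$. By Lemma~\ref{rat-split}, $E$ is
rationally split. So is $E'$, because $\rho_{\cO(1)}$ is pointed.

Proposition~\ref{two-lines} gives a path $\alpha$ in $\bC(Y\times\PP^N)$
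from $K\oplus\cO$ to $K'\oplus\cO$. After composing with a loop pulled
back from $Y$, we may assume that $\alpha$ is trivial on $Y\times\{*\}$.
By the $\A^1$-invariance in Lemma~\ref{patching}, it is then trivial on
each $Y\times U_w$, where $K'$ is identified with $K$.

Let $\tC$ be the fibre of $\bC\to\bC_{\leq1}$ over $K\oplus\cO$. It is a
simply connected pointed sheaf over $Y$. The map $\bB_K\to\bC$ is
pointed, and $\alpha$ makes $\bB_{K'}\to\bC$ pointed as well. Their
sources are simply connected, so both lift uniquely to pointed maps into
$\tC$. Let
\[
\xi\in[Y,\tC]\qquad\mbox{and}\qquad\xi'\in[Y\times\PP^N,\tC]
\]
be the images of $E$ and $E'$. Both become the base point in $\tC_\Q$.
They agree on each $Y\times U_w$, because there $\rho_{\cO(1)}$ is the
identity and $\alpha$ is trivial.

Now take $\xi$ as the base point. Then $\tC=B\cH$, where $\cH$ consists
of the sections of $\bI(E,E)$ that are locally homotopic to the
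identity. This sheaf of groups is connected. It is $\A^1$-invariant
because $\bI(E,E)$ is. Lemma~\ref{killing} gives an $n$ with
$(1\times\mu_n)^*\xi'=\xi$. Replace $\rho_L$ by $\rho_{L^n}$, and $M$ by
$Mn$. Then $E$ and $E'$ have the same class in $[Y\times\PP^N,\bC]$.

\medskip

\noindent{\em Step 3. Specialization.} Let $P\to\PP^N$ be the affine
variety of idempotent matrices of rank one and size $N+1$. On $Y\times P$
the class $E'$ is represented by a bundle. By Lemma~\ref{patching}, there
is an additive isomorphism $\eta:E\to E'$ over $Y\times P$. Let $-c$ be
its order.

Any pair $(F,L)$ as in the statement is pulled back from $(E,\cO(1))$ by
a morphism $X\to Y\times P$. By naturality, the pull-back of $E'$ is
isomorphic to $\rho_L(F)$. The pull-back of $\eta$ has order at least
$-c$.
\end{proof}

The last ingredient is a finiteness statement.

\begin{Lemma}\label{finite-orbit}
Let $K$ be a line bundle on $X$, where $\dim X\leq t$. Let $T$ be a
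pointed self-map of $\oB_K$ that acts on all homotopy sheaves as
multiplication by an integer $r$. If $F\in[X,\oB_K]$ is rationally split,
then the set $\{T^aF\mid a\geq0\}$ is finite.
\end{Lemma}

\begin{proof}
Let $\cF$ be the fibre of $\oB_K\to(\oB_K)_\Q$. Then $T$ acts on $\cF$,
and $F$ lifts to $[X,\cF]$. The sheaf $\cF$ is connected and pointed. Its
Postnikov tower consists of principal fibrations, because $\oB_K$ is
simply connected. There are exact sequences
\[
0\to\pi_{i+1}(\oB_K)\otimes\Q/\Z\to\pi_i(\cF)\to
\pi_i(\oB_K)_{\rm tors}\to0.
\]
Hence $H_i=H^i(X,\pi_i(\cF))$ is a torsion group annihilated by
$(T-r)^2$. So each element of $H_i$ generates a finite $\Z[T]$-module.

We show by induction on $i$ that every $x\in[X,\cF_{\leq i}]$ has a
finite forward orbit. This is clear for $i=0$. The group $H_i$ acts
transitively on each non-empty fibre of
$[X,\cF_{\leq i}]\to[X,\cF_{\leq i-1}]$, and the action is compatible
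with $T$. By induction, after replacing $x$ by an iterate, we have
$T^bx=u\cdot x$ for some $b\geq1$ and $u\in H_i$. Then
\[
T^{nb}x=(u+T^bu+\cdots+T^{(n-1)b}u)\cdot x
\]
takes only finitely many values as $n$ varies. This completes the
induction, and the case $i=t$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contract}]
Let $X$ be the base of $E$, and put $L=\det E$. Choose $m\geq1$ with
$m\kappa(E)=0$, and let $t,M,\rho,c$ be given by
Proposition~\ref{uniform}. Write $M=p^sM'$ with $p\nmid M'$. Choose an
even integer $e>|c|$ such that $q=p^e\equiv1\pmod{M'}$. Put
$j=(q-1)/M'$ and $K=L^{p^s}$. Then $K^q\otimes(L^{-j})^M=K$, so we have a
pointed map
\[
T:\ \oB_K\xrightarrow{\ F\mapsto F^{(q)}\ }\oB_{K^q}
\xrightarrow{\ \rho_{L^{-j}}\ }\oB_K.
\]
On an open set where $L$ is trivial, the second arrow is the identity and
the first is induced by the endomorphism $\phi^e$ of $SL_2$. By
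Lemma~\ref{torsion}$(a)$, $T$ acts on all homotopy sheaves as
multiplication by $q^2$.

Let $E_0=E^{(p^s)}$, which is additively isomorphic to $E$. Let $E_a$ be
a bundle representing $T^aE_0$. Frobenius pull-back preserves the
condition $m\kappa=0$. So $m\kappa(E_a)=0$ for all $a$, by
Proposition~\ref{uniform}$(a)$. By Proposition~\ref{uniform}$(b)$, there
are additive isomorphisms
\[
E_a\xrightarrow{\ \tau^e\ }E_a^{(q)}\longrightarrow E_{a+1}
\]
of order at least $e-c>0$.

By Lemmas~\ref{rat-split} and \ref{finite-orbit}, there are $a<b$ and a
linear isomorphism $E_b\cong E_a$. The composite
$E_a\to E_{a+1}\to\cdots\to E_b\cong E_a$ is an additive automorphism of
positive order, and $E_a$ is additively isomorphic to $E$.
\end{proof}

This completes the proofs of Theorems~\ref{zero-section} and \ref{main}.

{\small
\begin{thebibliography}{AHW2}
\bibitem[AF]{af} A. Asok, J. Fasel, A cohomological classification of
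vector bundles on smooth affine threefolds. Duke Math. J. {\bf 163}
(2014), 2561--2601.
\bibitem[AHW1]{ahw1} A. Asok, M. Hoyois, M. Wendt, Affine
representability results in $\A^1$-homotopy theory, I: vector bundles.
Duke Math. J. {\bf 166} (2017), 1923--1953.
\bibitem[AHW2]{ahw2} A. Asok, M. Hoyois, M. Wendt, Affine
representability results in $\A^1$-homotopy theory, II: principal bundles
and homogeneous spaces. Geom. Topol. {\bf 22} (2018), 1181--1225.
\bibitem[BhS]{bhs} B. Bhatt, P. Scholze, Projectivity of the Witt vector
affine Grassmannian. Invent. Math. {\bf 209} (2017), 329--423.
\bibitem[BMS]{bms} S. Bloch, M. P. Murthy, L. Szpiro, Zero cycles and the
number of generators of ideals. M\'em. Soc. Math. France {\bf 38} (1989),
51--74.
\bibitem[Bor1]{bo1} M. Boraty\'nski, A note on set-theoretic complete
intersection ideals. J. Algebra {\bf 54} (1978), 1--5.
\bibitem[Bor2]{bo2} M. Boraty\'nski, On a conormal module of smooth set
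theoretic complete intersections. Trans. Amer. Math. Soc. {\bf 296}
(1986), 291--300.
\bibitem[BrS]{brs} W. Bruns, R. Schw\"anzl, The number of equations
defining a determinantal variety. Bull. London Math. Soc. {\bf 22}
(1990), 439--445.
\bibitem[CN]{cn} R. C. Cowsik, M. V. Nori, Affine curves in
characteristic $p$ are set theoretic complete intersections. Invent.
Math. {\bf 45} (1978), 111--114.
\bibitem[Fer]{fe} D. Ferrand, Courbes gauches et fibr\'es de rang 2.
C. R. Acad. Sci. Paris S\'er. A {\bf 281} (1975), 345--347.
\bibitem[Ful]{fu} W. Fulton, Intersection theory. Second edition.
Springer-Verlag, Berlin, 1998.
\bibitem[GP]{gp} L. Gonz\'alez, F. Planas-Vilanova, Explicit minimal
generating sets of a family of prime ideals with unbounded minimal number
of generators in a three-dimensional power series ring. arXiv:2604.00638.
\bibitem[GOP]{gop} S. Goto, L. O'Carroll, F. Planas-Vilanova, Sally's
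question and a conjecture of Shimoda. Nagoya Math. J. {\bf 211} (2013),
137--161; arXiv:1209.0672.
\bibitem[HMR]{hmr} P. Hilton, G. Mislin, J. Roitberg, Localization of
nilpotent groups and spaces. North-Holland, Amsterdam, 1975.
\bibitem[HK]{hk} A. Hogadi, G. Kulkarni, Gabber's presentation lemma for
finite fields. J. Reine Angew. Math. {\bf 759} (2020), 265--289.
\bibitem[Lyu1]{ly1} G. Lyubeznik, A survey of problems and results on the
number of defining equations. Commutative algebra (Berkeley, 1987),
375--390, Springer-Verlag, New York, 1989.
\bibitem[Lyu2]{ly2} G. Lyubeznik, The number of defining equations of
affine algebraic sets. Amer. J. Math. {\bf 114} (1992), 413--463.
\bibitem[MK]{mk} N. Mohan Kumar, On two conjectures about polynomial
rings. Invent. Math. {\bf 46} (1978), 225--236.
\bibitem[Mor]{mo} F. Morel, $\A^1$-algebraic topology over a field.
Lecture Notes in Mathematics, 2052. Springer, Heidelberg, 2012.
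\bibitem[MV]{mv} F. Morel, V. Voevodsky, $\A^1$-homotopy theory of
schemes. Publ. Math. IH\'ES {\bf 90} (1999), 45--143.
\bibitem[Mur]{mu} M. P. Murthy, Complete intersections. Conference on
Commutative Algebra 1975, Queen's Papers in Pure and Appl. Math.
{\bf 42} (1975), 196--211.
\bibitem[Qui1]{qu1} D. Quillen, Some remarks on \'etale homotopy theory
and a conjecture of Adams. Topology {\bf 7} (1968), 111--116.
\bibitem[Qui2]{qu2} D. Quillen, Projective modules over polynomial rings.
Invent. Math. {\bf 36} (1976), 167--171.
\bibitem[Sal]{sa} J. D. Sally, Numbers of generators of ideals in local
rings. Marcel Dekker, New York, 1978.
\bibitem[Szp]{sz} L. Szpiro, Lectures on equations defining space curves.
Tata Institute of Fundamental Research, Bombay, 1979.
\end{thebibliography}}

\end{document}
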